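\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=25mm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\FL}{\mathfrak L}
\newcommand{\zz}{\mathfrak z}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Gross-Pitaevskii vortices in the hyperbolic plane]{The distorted Fourier transform and asymptotic stability for Gross-Pitaevskii vortices in the hyperbolic plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Landoulsi and Shahshahani constructed a distorted Fourier transform for the equivariant linearization of the Gross-Pitaevskii equation at the degree one vortex on the hyperbolic plane. They assumed that there are no gap eigenvalues, and left open whether the thresholds are resonant. We prove that there are neither eigenvalues nor resonances, for every degree and every curvature. For the vortex they considered we also remove the equivariance: the full linearized operator has exactly one internal mode, and this mode satisfies the Fermi golden rule. In both settings we obtain the distorted Fourier transform, global Strichartz estimates, and nonlinear asymptotic stability in the energy space, with no spectral hypothesis.
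\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We study the Gross-Pitaevskii equation
\begin{equation}\label{GP}
i\partial_t\Psi+\Delta\Psi+\mu(1-|\Psi|^2)\Psi=0,\qquad \mu>0,
\end{equation}
on the hyperbolic plane $\HH^2$ with metric $dr^2+\sinh^2r\,d\theta^2$. Up to a rescaling of time, this is the equation with unit coupling on the plane of curvature $-1/\mu$. For every integer $n\ge1$ it has a stationary solution $V=\rho(r)e^{in\theta}$ of finite energy, the vortex of degree $n$.

The stability theory of these solutions was begun by Landoulsi and Shahshahani \cite{LS}, for $n=1$, $\mu=2$ and equivariant perturbations. Their main theorem gives an $L^2$ bound and a distorted Fourier representation for the linearized flow, provided there is no eigenvalue in the spectral gap. They did not verify this hypothesis for the vortex, and they treated both a resonant and a non-resonant threshold because it was not known which occurs. Their stated goal is nonlinear asymptotic stability, with the equivariant problem as a first step. Here we settle both spectral questions and prove asymptotic stability, with and without equivariance.

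\subsection{The linearized operator around the vortex}
Put $s=\sinh r$ and $\Delta_\ell=\partial_r^2+\coth r\,\partial_r-\ell^2/s^2$. The profile is the unique nonnegative solution of
\begin{equation}\label{ode}
\Delta_n\rho+\mu(1-\rho^2)\rho=0,\qquad \rho(0)=0,\quad\rho(\infty)=1 .
\end{equation}
We show in Appendix~\ref{app} that $V$ is smooth and that
\begin{equation}\label{rho}
\tanh^n(r/2)\le\rho<1,\qquad 0<\rho'\le n\rho/s\qquad(r>0).
\end{equation}
For $n=1$ and $\mu=2$, substitution in \eqref{ode} shows that $\rho=\tanh r$.

Write $\Psi=V+h$ and $u=(h,\bar h)^T$. Then \eqref{GP} reads
\begin{equation}\label{evol}
i\partial_tu=\cH u+\sigma_3\mathcal N,\qquad \cH=\sigma_3L,\qquad
L=-\Delta+\mu\begin{pmatrix}2\rho^2-1&V^2\\ \bar V^2&2\rho^2-1\end{pmatrix},
\end{equation}
where $\mathcal N$ has first component $\mu(2V|h|^2+\bar Vh^2+|h|^2h)$, and its conjugate as second component. For $m\in\mathbb Z$, \emph{mode $m$} consists of the functions $(b(r)e^{i(n-m)\theta},-a(r)e^{-i(n+m)\theta})^T$, which we identify with $v=(b,a)^T\in L^2(s\,dr)^2$. On mode $m$, $\cH$ acts as $\cH_m=\sigma_3L_m$, where
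\[
L_m=\begin{pmatrix}-\Delta_{m-n}+\mu(2\rho^2-1)&-\mu\rho^2\\-\mu\rho^2&-\Delta_{m+n}+\mu(2\rho^2-1)\end{pmatrix}.
\]
Equivariant perturbations form mode $0$. Since $\sigma_1\cH_m\sigma_1=-\cH_{-m}$, it is enough to study positive energies. Set
\[
\lambda_0=\tfrac14\sqrt{1+8\mu},\qquad k(\lambda)^2=\sqrt{\mu^2+\lambda^2}-\mu-\tfrac14,\qquad k(\lambda)>0\ \text{ for }|\lambda|>\lambda_0 .
\]
A solution of $\cH_mv=zv$ is \emph{regular} if $b=O(r^{|m-n|})$ and $a=O(r^{|m+n|})$ at the origin. A \emph{resonance} is a nonzero regular solution at $z=\pm\lambda_0$ with $s^{1/2}v$ bounded.

\subsection{Main results}
We work in two settings.
\begin{itemize}
\item[(E)] The degree $n\ge1$ and $\mu>0$ are arbitrary, and all functions lie in mode $0$.
\item[(F)] $n=1$ and $\mu=2$, and no symmetry is imposed.
\end{itemize}

\begin{theorem}\label{T1}
In both settings $e^{-it\cH}$ is bounded on $L^2$ uniformly in $t\in\R$, and the following hold.
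\begin{enumerate}
\item The spectrum of $\cH$ is real. Its essential part is $\{|\lambda|\ge\lambda_0\}$, and it contains no eigenvalue. No mode has a resonance.
\item In setting \textup{(E)} there are no eigenvalues at all. In setting \textup{(F)} there are exactly two, $\pm\omega$. They are simple, lie in the modes $\pm1$, and $\frac23\le\omega<\frac34$.
\item Let $P_c$ be the spectral projection onto $\{|\lambda|\ge\lambda_0\}$. For each mode and each $|\lambda|>\lambda_0$ there is a real regular solution $\Theta_m(\cdot,\lambda)$ of $\cH_m\Theta=\lambda\Theta$ such that
\begin{equation}\label{dft}
\ip{F(\cH_m)P_cv}{\tilde v}=\int_{|\lambda|>\lambda_0}F(\lambda)\ip{\sigma_3v}{\Theta_m(\cdot,\lambda)}\ip{\Theta_m(\cdot,\lambda)}{\tilde v}\frac{\sgn\lambda\,d\lambda}{\pi k(\lambda)}
\end{equation}
for all $v,\tilde v\in C_c^\infty(0,\infty)^2$ and all bounded Borel $F$, in particular for $F(\lambda)=e^{-it\lambda}$.
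\item Let $w=\cosh^{-1/4}r$. If $2<p,q<\infty$ and $\frac1p+\frac1q\ge\frac12$, then
\[
\|e^{-it\cH}P_cu\|_{L^q_tL^p_x}+\|we^{-it\cH}P_cu\|_{L^2_tH^{1/2}_x}\lesssim\|u\|_{L^2}.
\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{T2}
In both settings there is $\epsilon_0>0$ with the following property. If $\|h_0\|_{H^1(\HH^2)}=\epsilon\le\epsilon_0$, then the solution $\Psi=V+h$ of \eqref{GP} with $h(0)=h_0$ is global and $\sup_t\|h(t)\|_{H^1}\lesssim\epsilon$. There are $u_\pm=P_cu_\pm\in H^1$ such that
\[
\|u(t)-e^{-it\cH}u_\pm\|_{H^1}\to0\qquad\text{as }t\to\pm\infty .
\]
Moreover $\|\Psi(t)-V\|_{L^p}\to0$ for every $2<p<\infty$.
\end{theorem}

\begin{remark}
For $n=1$ and $\mu=2$, $\cH_0$ is unitarily equivalent to twice the operator $i\mathcal L_{GP}$ of \cite{LS}. Thus their Assumption 2 holds for the vortex, and their non-resonant case is the one that occurs. By part (2), the absence of gap eigenvalues fails once equivariance is dropped.
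\end{remark}

\begin{remark}
Perturbations in $H^1$ do not change the boundary value $e^{in\theta}$ at infinity, so no modulation of phase or position is needed. We make no claim about large data, or about non-equivariant perturbations when $(n,\mu)\ne(1,2)$.
\end{remark}

The proofs have three main steps.
\begin{enumerate}
\item Gap eigenvalues and resonances are excluded by a pair of Hardy inequalities, one for each component, whose weights have a large enough product. In setting (E) this rests on a pointwise inequality for $\rho$ that is uniform in $n$ and $\mu$.
\item In setting (F) the second harmonic $2\omega$ lies in the continuous spectrum of mode $2$. We prove that its coupling coefficient does not vanish, using comparison arguments for the two ODE systems involved. Every number in that proof bounds an explicit elementary quantity and can be checked by hand.
\item Formula \eqref{dft} and Plancherel's theorem in time bound the amplitude of the internal mode in $L^4_t$. Strichartz estimates then close the nonlinear argument without normal forms.
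\end{enumerate}

\subsection{References}
The closest work is \cite{LS}. Its Euclidean counterparts are \cite{CGP,LSS}, and orbital stability on $\R^2$ is proved in \cite{GPS}. Other vortex models are treated in \cite{LS2,LPPSS}. The series \cite{LPPSS} proves equivariant asymptotic stability for the planar abelian Higgs vortex, and verifies a Fermi golden rule by rigorous numerics. Exact global vortices on anti-de Sitter space, whose spatial slices are hyperbolic planes, appear in \cite{AdS}, and we claim no novelty for the formula $\rho=\tanh r$.

Lemma~\ref{emb} extends to all modes a sign argument of \cite{CGP}, which is also used in \cite{LS}. The use of the translation mode as a positive supersolution is familiar from \cite{Mi,dPFK}. Our Green's kernel follows \cite{KS,LSS,LS}. For dispersion and Morawetz multipliers on hyperbolic space see \cite{AP,BCS,IS}, and for matrix operators see \cite{BM}. The passage from resolvent bounds to Strichartz estimates follows \cite{Ka,RS}. Radiation damping goes back to \cite{Si,BP,SW}; see \cite{CM} for the energy space.

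\subsection{Organization of the paper}
Section~\ref{S2} locates the spectrum and proves the $L^2$ bound. Section~\ref{S3} constructs the distorted Fourier transform. Section~\ref{S4} proves the Fermi golden rule, and Section~\ref{S5} the Strichartz estimates. Theorem~\ref{T2} is proved in Section~\ref{S6}.

\subsection{Notation and conventions}
We use $\sigma_1=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, $\sigma_3=\operatorname{diag}(1,-1)$, and
\[
y=1/\cosh r,\qquad \tau=y^2,\qquad x=1-\tau=\tanh^2r .
\]
The volume is $s\,dr\,d\theta/2\pi$, and $\ip\cdot\cdot$ and $\|\cdot\|$ refer to $L^2$. Implicit constants may depend on $n$, $\mu$ and Lebesgue exponents. We use the ground state inequality repeatedly: if $\FL$ is a radial Schr\"odinger operator and $\psi>0$ on an open interval, then
\begin{equation}\label{gs}
\ip{\FL f}{f}\ge\int(\FL\psi/\psi)|f|^2s\,dr
\end{equation}
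for $f$ in the form closure of the test functions on that interval. Test functions on $(0,\infty)$ are dense in all our form domains.

\section{Spectral properties of the linearized operator}\label{S2}

\subsection{Solutions near $0$ and near $\infty$}
The regular solutions of $\cH_mv=zv$ form a two-dimensional space. They are parametrized by the two leading coefficients at $r=0$ and are entire in $z$. By \eqref{rho}, the function $\mathbf v=s^{1/2}v$ solves $\mathbf v''=(\mathbb V(z)+O(e^{-r}))\mathbf v$ at infinity. The constant symmetric matrix $\mathbb V(z)$ has eigenvalues $-k(z)^2$ and $\kappa^2=k^2+2\mu+\frac12$, with eigenvectors
\[
e_1=\frac{(1,\nu)^T}{\sqrt{1+\nu^2}},\qquad e_2=\frac{(-\nu,1)^T}{\sqrt{1+\nu^2}},\qquad \nu(z)=\frac{\mu}{z+\sqrt{\mu^2+z^2}} .
\]
Let $z$ be near $(0,\infty)$ with $\im z\ge0$, and take $\im k\ge0$. The usual fixed point argument at infinity (see \cite[Section 5]{KS} or \cite[Section 5]{LS}) gives solutions
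\[
J=e^{ikr}(e_1+o(1)),\qquad E=e^{-\kappa r}(e_2+o(1)).
\]
These asymptotics can be differentiated and are locally uniform in $z$, and $J,E$ are continuous in $z$, also at $z=\lambda_0$. They span the decaying solutions when $\im k>0$, and the bounded ones when $z=\lambda_0$. For $z>\lambda_0$ the solutions bounded at infinity are spanned by $J,\bar J,E$.

In the variables $\phi=b-a$ and $f=b+a$, the equation $\cH_mv=\lambda v$ becomes
\[
\FL_2\phi=cf,\quad \FL_1f=c\phi,\qquad c=\lambda+\frac{2mn}{s^2},\quad \FL_j=-\Delta_0+\frac{m^2+n^2}{s^2}+\mu\big((2j-1)\rho^2-1\big).
\]

\begin{lemma}\label{emb}
In both settings, $s^{-1/2}E$ is not regular for any $\lambda>0$.
\end{lemma}
\begin{proof}
There are $\psi_j>0$ with $\FL_j\psi_j=U_j\psi_j$, $U_j\ge0$ and $\sqrt{U_1U_2}\ge2|m|n/s^2$. For $m=0$ take $\psi_1=\psi_2=\rho$. For $m\neq0$ in setting (F) take $\psi_1=1$ and $\psi_2=\tau$. Then $s^2U_1=m^2-1+2\tau$ and $s^2U_2=m^2-1+2/\tau$, so $s^2\sqrt{U_1U_2}\ge m^2+1$.

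Since $0<\nu<1$, the solution $-s^{-1/2}E$ has $\phi_2:=\phi>0$ and $\phi_1:=-f>0$ for large $r$. The functions $P_j=s\psi_j^2(\phi_j/\psi_j)'$ tend to $0$ at infinity, because $\kappa>\frac12$, and
\[
P_j'=s\psi_j(U_j\phi_j+c\phi_{3-j}).
\]
The set $\{c\ge0\}$ is a half-line. Integrating inward, we get $P_j<0<\phi_j$ on all of it. The function $\mathcal J=\sum_jP_j\phi_j/\psi_j$ is therefore negative for large $r$, and
\[
\mathcal J'\ge s\,(U_1\phi_1^2+U_2\phi_2^2+2c\phi_1\phi_2)\ge0 .
\]
The last inequality is clear where $c\ge0$. Elsewhere it holds because $|c|\le2|m|n/s^2$. Hence $\mathcal J(0+)<0$, whereas $\mathcal J(0+)=0$ for a regular solution.
\end{proof}

Thus there is no eigenvalue in $\{|\lambda|\ge\lambda_0\}$. To study the gap we use the form
\[
q_m(v)=\ip{(L_m-\lambda_0\sigma_3)v}{v}.
\]
Call it \emph{strictly positive} on a subspace if there $q_m(v)\ge\int\varepsilon(r)|v|^2s\,dr$ for some continuous $\varepsilon>0$. If $v$ is a resonance at $\lambda_0$, and $\chi_R=\chi(r/R)$ is a cutoff equal to $1$ near $0$, then
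\begin{equation}\label{cut}
q_m(\chi_Rv)=\int\chi_R'^2|v|^2s\,dr\to0\qquad(R\to\infty).
\end{equation}
So strict positivity on the whole mode excludes resonances.

\subsection{The equivariant mode}
In this subsection $m=0$, and we abbreviate
\[
P=n^2/s^2,\quad N=\mu\rho^2,\quad Q=\mu-N,\quad q=\rho'/\rho,\quad F=(Q-P)/q .
\]
By \eqref{rho}, $q>0$ and $q^2\le P$.

\begin{lemma}\label{key}
Wherever $F>0$ we have $F^2+F<2N$.
\end{lemma}
\begin{proof}
From $q'=-Fq-q\coth r-q^2$ and $(Q-P)'=2P\coth r-2Nq$ we get
\[
F'=2(P/q)\coth r-2N+F(F+\coth r+q).
\]
Let $G=F^2+F-2N$. If $F>0$ and $G\ge0$, then $F'\ge G+(F+2)q>0$. Using $2N\le F^2+F$, we also get
\[
G'=(2F+1)F'-4Nq\ge(2F+1)\big(G+(F+2)q\big)-2(F^2+F)q>G .
\]
So both conditions persist as $r$ increases, and $F\to\infty$. Then $F'\ge F^2-2\mu$ forces $F$ to blow up at a finite radius, which is impossible.
\end{proof}

\begin{prop}\label{equiv}
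For all $n$ and $\mu$, we have $L_0\ge\frac14$, and $q_0$ is strictly positive.
\end{prop}
\begin{proof}
Let $d=(\coth r-1)/2>0$, and let $\xi=e^{-r/2}/(1+d)=2se^{-3r/2}$. Equation \eqref{ode} gives
\[
\FL_1(\rho e^{-r/2})=W_1\rho e^{-r/2},\qquad W_1=\tfrac14+q+d,
\]
and $\FL_2=\FL_1+2N$. Differentiating \eqref{ode} gives $\FL_2\rho'=\rho\,(2P\coth r-q/s^2)$. Since $\xi'=(\coth r-\frac32)\xi$, it follows that
\[
\FL_2(\rho'\xi)=\rho\xi\big[3P-Q-\tfrac34q+d(4Q+3q)\big].
\]
For the positive function $\psi=\rho e^{-r/2}+\rho'\xi$, the quotient $W_2=\FL_2\psi/\psi$ therefore satisfies
\[
(1+q+d)W_2\ge B+d(2\mu+\tfrac14),\qquad B=2N+\tfrac14+\tfrac14q+3P-Q .
\]
Using $\mu=N+Q$ and $Q=P+Fq$, we compute
\[
(1+4q)B-(2\mu+\tfrac14)(1+q)=q\big[1+q+6N+6P-3F(1+2q)\big].
\]
The bracket is positive if $F\le0$. If $F>0$, it is at least $1+3F^2-6Fq+6q^2>0$, by Lemma~\ref{key} and $P\ge q^2$. In particular $B>0$. Since $4W_1\ge1+4q$, we conclude that $4W_1W_2>2\mu+\frac14$, that is, $W_1W_2>\lambda_0^2$. By \eqref{gs},
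\[
2q_0(v)\ge\int\big(W_2|\phi|^2+W_1|f|^2-2\lambda_0|\phi f|\big)s\,dr,
\]
and the integrand is positive definite. Finally $\FL_2\ge\FL_1\ge W_1\ge\frac14$.
\end{proof}

\subsection{All modes of the degree one vortex}
Now let $\rho=\tanh r$. Then $\rho^2=x$, and the diagonal potential in $L_m$ is $2-4\tau$. Differentiation gives, for $\ell\ge0$,
\begin{equation}\label{PT}
-\Delta_\ell(\rho^\ell y^p)=\big[p(1-p)+(p+\ell)(p+\ell+1)\tau\big]\rho^\ell y^p .
\end{equation}
Also, if $\psi'/\psi=-\rho\,g(\tau)$, then
\begin{equation}\label{Ric}
-\Delta_0\psi/\psi=\mathcal R[g]:=(1+\tau)g-2\tau x\,\partial_\tau g-xg^2 .
\end{equation}

\begin{prop}\label{full}
In setting \textup{(F)}, $L$ is bounded below by a positive constant. The form $q_m$ is strictly positive for $m\ne1$, and $q_1$ is strictly positive on a subspace of codimension one. Moreover $L_1\ge\frac23\sigma_3$, while $L_1-\frac34\sigma_3$ takes negative values.
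\end{prop}
\begin{proof}
By \eqref{gs} and \eqref{PT} with $p=\frac12$, we have $-\Delta_0\ge\frac14+\frac34\tau$, and $-\Delta_\ell\ge\frac14+\frac{15}4\tau$ for $\ell\ne0$. This gives $L_m\ge\frac14$ for $|m|\ne1$. For $m\neq1$ it gives
\begin{equation}\label{qm}
q_m(v)\ge\int\Big[\big(\tfrac94-\lambda_0-\tfrac14\tau\big)|b|^2+\big(\tfrac94+\lambda_0-\tfrac{13}4\tau\big)|a|^2-4x|ab|\Big]s\,dr .
\end{equation}
Since $1<\lambda_0<2$, the first two coefficients exceed $(\frac94\mp\lambda_0)x$. The product of these is $4x^2$, so $q_m$ is strictly positive.

The function $\psi=y^{1/2}(1-2\tau)$ solves $-\Delta_0\psi=(\frac14+\frac{35}4\tau)\psi$ and vanishes at a single radius $r_*$. Apply \eqref{gs} on each side of $r_*$. Then \eqref{qm} holds also for $m=1$, provided $b(r_*)=0$.

Next consider $L_1-\frac23\sigma_3$. Use \eqref{PT} with $(\ell,p)=(2,\frac23)$ for $a$. For $b$ use \eqref{Ric} with $g=\frac43-\frac25x^2$, together with $x^5\le x^3$. The diagonal entries are then bounded below by
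\[
W_b=x\big(\tfrac89-\tfrac{12}5x+\tfrac{218}{75}x^2\big),\qquad W_a=\tfrac{26}9(3-2x).
\]
Expanding in the monomials $x^j\tau^{3-j}$, we find
\[
\tfrac9{26x}(W_aW_b-4x^2)\ge\tau\,(2.6\tau^2-2.4\tau x+0.7x^2)\ge0 .
\]
Hence $L_1\ge\frac23\sigma_3$. Since $0\le W_b\le1.4$, we also have $(W_b+\frac23)(W_a-\frac23)-4x^2>\frac12$. So $L_{\pm1}$ are bounded below by a positive constant.

Finally take $b=y^{5/6}(3+2\tau)$ and $a=y^{5/6}x(2-\tau)$. By \eqref{PT}, the value of the form $L_1-\frac34\sigma_3$ is the integral against $y^{5/3}s\,dr$ of
\[
\tfrac{450-1353\tau+380\tau^2+988\tau^3}{36}+x^2\,\tfrac{416+956\tau-2324\tau^2+871\tau^3}{36}-4x^2(6+\tau-2\tau^2).
\]
Since $\int\tau^jy^{5/3}s\,dr=3/(2+6j)$, this integral is less than $11.04+12.11-23.29<0$.
\end{proof}

\subsection{The $L^2$ bound and the discrete spectrum}
In both settings $\ip{Lu}{u}\simeq\|u\|_{H^1}^2$. For this inner product on $H^1$, the operator $\cH^{-1}=L^{-1}\sigma_3$ is bounded, injective and self-adjoint. So $\cH$ has a bounded Borel functional calculus on $H^1$. It has one on $H^{-1}$ too, because $\cH:H^1\to H^{-1}$ is an isomorphism. By interpolation,
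\begin{equation}\label{calc}
\|F(\cH)\|_{L^2\to L^2}\lesssim\sup|F|,\qquad F(\cH)^*=\sigma_3\bar F(\cH)\sigma_3 .
\end{equation}
This proves the bound on $e^{-it\cH}$, and shows that the spectrum is real.

The form $[u,\tilde u]=\ip{\sigma_3\sgn(\cH)u}{\tilde u}=\ip{L|\cH|^{-1}u}{\tilde u}$ is nonnegative and bounded on $L^2$. Apply the Cauchy-Schwarz inequality to $\|u\|^2=[u,\sgn(\cH)\sigma_3u]$. This gives
\begin{equation}\label{norm}
[u,u]\simeq\|u\|^2 .
\end{equation}

By the min-max principle for $\cH_m^{-1}$, the spectral subspace of $\cH_m$ for $(0,\lambda_0)$ has dimension equal to the Morse index of $q_m$. Propositions \ref{equiv} and \ref{full} now give Theorem~\ref{T1}(2).

Let $\zeta=(b,a)^T$ be the eigenfunction of $\cH_1$ for $\omega$, normalized by $\ip{\sigma_3\zeta}\zeta=1$. It maximizes $\ip{\sigma_3v}v/\ip{L_1v}v$, and so does $(|b|,|a|)^T$. By simplicity and the strong maximum principle, we may take $a,b>0$ on $(0,\infty)$. Since $E$ has components of opposite signs, $s^{1/2}\zeta$ has a nonzero component along $J$. Thus, as $r\to\infty$,
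\begin{equation}\label{zas}
\frac ab\to\nu(\omega),\qquad -\frac{b'}b\to\tfrac12+\big(\tfrac94-\sqrt{4+\omega^2}\big)^{1/2}>\tfrac45,\qquad|\zeta|+|\nabla\zeta|\lesssim y^{4/5}.
\end{equation}

It remains to exclude a resonance $v$ at $\lambda_0$ in mode $1$. Choose $c$ so that the first component of $v+c\zeta$ vanishes at $r_*$. Green's formula gives $\ip{\sigma_3v}\zeta=0$. By \eqref{cut}, $q_1(\chi_Rv+c\zeta)\to|c|^2q_1(\zeta)\le0$. Strict positivity forces $v=-c\zeta$, which is impossible because $\omega\ne\lambda_0$.

\section{Green's kernel and the jump of the resolvent}\label{S3}
Fix a mode and work with $\mathbf v=s^{1/2}v$. Let the columns of $\Phi$ be a basis of regular solutions, and put
\[
\Upsilon=[J\ \ E],\qquad D(z)=\Phi'^T\Upsilon-\Phi^T\Upsilon' .
\]
The Wronskian $\mathbf v_1'\cdot\mathbf v_2-\mathbf v_1\cdot\mathbf v_2'$ vanishes on the span of $\Phi$ and on the span of $\Upsilon$. So $D(z)$ is singular exactly when some $\mathbf v=c_1J+c_2E\ne0$ is regular.

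This does not happen for $z=\lambda_0$, as there is no resonance. For $z>\lambda_0$, the constant $\im(\bar{\mathbf v}\cdot\mathbf v')$ equals $0$ at the origin and $k|c_1|^2$ at infinity. Hence $c_1=0$, which contradicts Lemma~\ref{emb}. Therefore the kernel of $(L_m-z\sigma_3)^{-1}$,
\begin{equation}\label{green}
\mathcal G(r,r',z)=\Upsilon(r)D^{-1}\Phi(r')^T\quad(r>r'),\qquad\mathcal G(r',r,z)=\mathcal G(r,r',z)^T,
\end{equation}
extends continuously from $\im z>0$ to $[\lambda_0,\infty)$.

For $\lambda>\lambda_0$, the regular solutions meet the span of $J,\bar J,E$ nontrivially. The intersection is a line, since otherwise it would contain a regular element of the span of $J,E$. It is invariant under conjugation. So it is spanned by a real solution, which we normalize by
\[
s^{1/2}\Theta_m(r,\lambda)=\sin(kr+\delta)\,e_1+o(1).
\]
Locally in $\lambda$, this solution can be chosen continuous in $\lambda$ and uniformly bounded.

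Let $\mathbf f$ be a real test function and $\mathbf v=\mathcal G(\lambda+i0)\mathbf f$. Then $\mathbf v=c_1J+c_2E$ for large $r$. Green's formula, applied with $\bar{\mathbf v}$ and with $s^{1/2}\Theta_m$, gives
\[
\im\int\mathbf f\cdot\mathbf v\,dr=k|c_1|^2,\qquad\Big|\int\mathbf f\cdot s^{1/2}\Theta_m\,dr\Big|=k|c_1| .
\]
By polarization, $\im\mathcal G(\lambda+i0)=k^{-1}(s^{1/2}\Theta_m)\otimes(s^{1/2}\Theta_m)$.

Now $(\cH_m-z)^{-1}=(L_m-z\sigma_3)^{-1}\sigma_3$. Stone's formula and the continuity of \eqref{green} give \eqref{dft} on the positive half-line. The negative half-line follows by symmetry, with $\Theta_m(\cdot,-\lambda)=\sigma_1\Theta_{-m}(\cdot,\lambda)$. Formula \eqref{dft} also shows that every $|\lambda|\ge\lambda_0$ lies in the spectrum. This completes the proof of Theorem~\ref{T1}(1)--(3).

\section{The Fermi golden rule}\label{S4}
Throughout this section we are in setting (F). Let $\zeta=(b,a)^T$ be as above, and put
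\[
\Omega=2\omega\in[\tfrac43,\tfrac32],\qquad (B,A)^T=\Theta_2(\cdot,\Omega).
\]
Note that $\Omega>\lambda_0$.

\begin{prop}\label{FGR}
We have $\displaystyle\Gamma:=\int_0^\infty\rho\,\big[(b^2-2ab)B+(2ab-a^2)A\big]s\,dr\ne0$.
\end{prop}

We will show that the integrand has one sign up to the radius $R_0$ defined by $\sinh R_0=3$, where $\tau=\frac1{10}$. We then show that the rest of the integral is too small to cancel this part.

\subsection{The internal mode}
\begin{lemma}\label{mode}
Let $\alpha=a/b$ and $g=-b'/(\rho b)$. Then
\[
g\ge\max\big(\tfrac12,\ \tfrac45-\tfrac65\tau^2\big),\qquad 0<\alpha\le\alpha_+:=\tfrac12x+\tfrac29x^3 .
\]
\end{lemma}
\begin{proof}
The eigenvalue equations give
\[
\mathcal R[g]=4\tau-2+\omega+2x\alpha,\qquad
\mathcal S[\alpha]:=-\Delta_2\alpha+2g\rho\,\alpha'+2\omega\alpha+2x\alpha^2-2x=0 .
\]
Let $\nu_1=\nu(\omega)$, so that $\nu_1^2+\omega\nu_1=1$ and $0.69<\nu_1<0.721$. We use two comparison principles.

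First, suppose that $\tilde\alpha\ge0$, $\mathcal S[\tilde\alpha]\ge0$ and $\tilde\alpha(\infty)\ge\nu_1$. Then $\alpha\le\tilde\alpha$. Indeed, $\alpha(0)=0$, $\alpha(\infty)=\nu_1$, and $\alpha-\tilde\alpha$ cannot have a positive interior maximum.

Second, suppose that $\mathcal R[g]\ge\mathcal R[p]=p(1-p)+p(1+p)\tau$ on $(0,r_1)$ for a constant $p$. Then $g\ge p$ there, as one sees by integrating the Wronskian of $b$ and $y^p$ from $0$.

Since $\mathcal R[g]\ge4\tau-\frac43$, the second principle gives $g\ge-0.77$ everywhere, and $g\ge\frac12$ for $\tau\ge\frac12$. Hence
\[
\mathcal S[\nu_1x]=\nu_1x\tau\,\big(6+4g-2\nu_1(1+x)\big)\ge0,
\]
and so $\alpha\le\nu_1x$. Consequently
\[
\mathcal R[g]\le\sqrt{4+\omega^2}-2+4(1-\nu_1)\tau+2\nu_1\tau^2\le0.14+1.24\tau+1.45\tau^2 .
\]
For $g_0=\frac45-\frac65\tau^2$ and $\tau\le\frac12$, we have
\[
\mathcal R[g_0]=0.16+1.44\tau+5.52\tau^2-7.92\tau^3-1.44\tau^4x\ge0.16+1.44\tau+1.38\tau^2>\mathcal R[g].
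\]
By \eqref{zas}, $g>g_0$ for large $r$. If $g=g_0$ somewhere in $\{\tau\le\frac12\}$, then at the largest such radius \eqref{Ric} would give $(g-g_0)'<0$, which is absurd. This proves the bound on $g$.

Now use $g\ge\frac12$ and $\omega\ge\frac23$, together with $-\Delta_2x=6\tau x$ and $-\Delta_2x^3=42\tau x^3-32\tau x^2$. We obtain
\[
x^{-1}\mathcal S[\alpha_+]\ge\tfrac83-\tfrac{100}9x+\tfrac{1003}{54}x^2-\tfrac{32}3x^3+\tfrac49x^4+\tfrac8{81}x^6\ge\tau\,(2\tau^2-4\tau x+3x^2)\ge0 .
\]
For the middle inequality, use $x^4\ge2x^3-x^2$ and $x^6\ge4x^3-3x^2$, and expand the resulting cubic in the monomials $x^j\tau^{3-j}$. Since $\alpha_+(\infty)=\frac{13}{18}>\nu_1$, we get $\alpha\le\alpha_+$.
\end{proof}

\subsection{The radiating mode up to its first maximum}
Write $B=\rho y^{1/2}U$ and $A=\rho^3y^{1/2}W$, and let $D_j=\rho^{-j}\partial_r\rho^j\partial_r$. By \eqref{PT},
\begin{equation}\label{UW}
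D_3U=\big(\tfrac94-\Omega-\tfrac14\tau\big)U-2x^2W,\qquad D_7W=\big(\tfrac94+\Omega+\tfrac{47}4\tau\big)W-2U .
\end{equation}
The functions $U,W$ are bounded, $U'(0)=W'(0)=0$, and $(U(0),W(0))\ne0$. Also $U$ changes sign at arbitrarily large radii. For any function $\vartheta$, the difference $Z=W-\vartheta U$ satisfies
\begin{equation}\label{Z}
D_7Z=\big(\tfrac94+\Omega+\tfrac{47}4\tau+2x^2\vartheta\big)Z+\big[\vartheta(2\Omega+12\tau+2x^2\vartheta)-2-D_7\vartheta\big]U-\big(2\vartheta'+\tfrac{4\tau\vartheta}{\rho}\big)U' .
\end{equation}
From now on $\nu=\nu(\Omega)$, $k=k(\Omega)$ and $\vartheta_+=2/(\frac94+\Omega)$. We record that
\begin{equation}\label{num}
\tfrac12\le\nu<0.536,\quad0.39<k\le\tfrac12,\quad2<\kappa<2.18,\quad\vartheta_+<0.559,\quad0<\vartheta_+-\nu=\tfrac12\vartheta_+\nu k^2<0.04 .
\end{equation}

\begin{lemma}\label{core}
After a change of sign, $U(0)>0$ and $U'>0$ for small $r>0$. Let $R$ be the first positive zero of $U'$. Then $R>R_0$, and on $[0,R]$ we have $\frac38xU\le W\le\vartheta_+U$ and $(y^{1/2}U)'\le0$.
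\end{lemma}
\begin{proof}
\emph{The lower bound on $W$.} Take $\vartheta=\frac38x$ in \eqref{Z}, so that $D_7\vartheta=\frac38(20\tau^2-4\tau)$. The square bracket is at most
\[
\tfrac38\big(\tfrac{15}4+\tfrac{49}4\tau-32\tau^2\big)-2<-0.1 .
\]
Moreover $D_3U=cU-2x^2Z$, where $c=\frac94-\Omega-\frac14\tau-\frac34x^3\ge\frac12\tau$. Thus $(U,\rho^3U',-Z,-\rho^7Z')$ solves a first order linear system with nonnegative coefficients. The cone
\[
\mathcal K=\{U\ge0,\ U'\ge0,\ Z\le0,\ Z'\le0\}
\]
is therefore forward invariant, also from $r=0$. For a nonzero solution in $\mathcal K$, $D_7(-Z)$ is eventually bounded below by a positive constant, so $Z$ is unbounded. Hence neither $(U,W)$ nor $(-U,-W)$ ever lies in $\mathcal K$.

At $r=0$ this gives $U(0)W(0)>0$, and we take both positive. Then $D_3U(0)>0$, so $U'>0$ for small $r>0$. A first zero of $Z$ in $(0,R]$ would be a point of $\mathcal K$. So $Z>0$ on $[0,R]$.

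\emph{The growth of $U$.} We have
\[
c\le\min\big(\tfrac16+2\tau,\ \tfrac{11}{12}-\tfrac14\tau\big)\le\tfrac14+\tfrac74\tau=y^{1/2}D_3y^{-1/2}.
\]
Integrating the Wronskian of $U$ and $y^{-1/2}$ gives
\begin{equation}\label{grow}
U'\le\tfrac12\rho U\quad\text{on every interval $[0,r]$ on which $U>0$ and $W\ge\tfrac38xU$.}
\end{equation}

\emph{The upper bound on $W$.} Let $Z_+=W-\vartheta_+U$. Suppose that $Z_+(r_1)\ge0$ for a first $r_1\in[0,R]$. Then $Z_+'(r_1)\ge0$ and $W'(r_1)\ge0$. As long as $U>0$ and $Z_+\ge0$, \eqref{grow} remains valid and $D_7W\ge0$. By \eqref{Z},
\[
D_7Z_+\ge\big[2(\vartheta_+^2+\Omega\vartheta_+-1)+\vartheta_+\tau(10-4\vartheta_+)\big]U>0,
\]
because $\nu^2+\Omega\nu=1$ and $\vartheta_+>\nu$. So $Z_+$, $Z_+'$ and $W'$ stay nonnegative up to the first zero of $U$. At that point $(-U,-W)\in\mathcal K$, a contradiction.

\emph{The location of $R$.} On $[0,R]$ we now have $D_3U\ge(\frac94-\Omega-\frac14\tau-2x^2\vartheta_+)U$. The coefficient decreases in $\Omega$, so it is at least $T(x)=\frac12+\frac14x-\frac{16}{15}x^2$. This concave function satisfies
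\[
T\ge\tfrac12(1-x)\ \text{ on }[0,0.7],\qquad T>0\ \text{ on }[0,0.8],\qquad T\ge-1.39(x-0.8)\ \text{ on }[0.8,0.9].
\]
Suppose that $R\le R_0$, and scale so that $U(0)=1$. Then $1\le U\le10^{1/4}<1.78$ on $[0,R]$. Since $\rho^3dr=x\,dx/(2\tau)$,
\[
0=2\rho^3U'(R)\ge\int_0^{x(R)}\frac{xT}{1-x}\,U\,dx .
\]
The right side is positive if $x(R)\le0.8$. Otherwise it is at least $0.1225-9\cdot1.78\cdot1.39\cdot0.005>0$. Hence $R>R_0$.
\end{proof}

\subsection{The radiating mode beyond its first maximum}
Let $\xi=r-R\ge0$. Let $(\mathbf B,\mathbf A)$ be the multiple of $(\rho^{3/2}U,\rho^{7/2}W)=s^{1/2}(B,A)$ with $\mathbf B=1$ at $\xi=0$. Put $X=\mathbf B+\nu\mathbf A$ and $Y=\mathbf A-\nu\mathbf B$.

\begin{lemma}\label{tail}
For $\xi\ge0$ we have $X\ge-(\xi-2)_+$ and $|Y|\le\frac18(1+2.1\xi)e^{-2\xi}$.
\end{lemma}
\begin{proof}
The equations are
\[
X''=(-k^2+p_1)X+p_3Y,\qquad Y''=(\kappa^2+p_2)Y+p_3X .
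\]
With $\gamma_1=\Omega/\sqrt{4+\Omega^2}\in[0.554,0.6]$ and $\gamma_2=2/\sqrt{4+\Omega^2}\in[0.8,0.833]$, the coefficients are
\[
s^2p_1=\tfrac{19}4-4\gamma_1-(4-2\gamma_2)x,\quad s^2p_2=\tfrac{19}4+4\gamma_1-(4+2\gamma_2)x,\quad s^2p_3=4\gamma_2+2\gamma_1x .
\]
Since $x\ge0.9$ and $s^2\ge9e^{2\xi}$, we get
\[
|p_1|\le\tfrac1{20}e^{-2\xi},\qquad0\le p_2\le\tfrac14e^{-2\xi},\qquad|p_3|\le\tfrac12e^{-2\xi}.
\]

Next consider the data at $\xi=0$. There $U'=0$ and $U''\le0$. So \eqref{UW} gives $\mathbf A=xW/U\ge\frac12(\frac94-\Omega)=\nu-\frac12k^2$, and Lemma~\ref{core} gives $\mathbf A\le\vartheta_+$. Also $\mathbf B'=3\rho/(2s^2)$. By \eqref{num},
\[
-\tfrac18\le Y(0)\le0.04,\qquad\tfrac{19}{16}\le X(0)\le1.3,\qquad0\le\mathbf B'(0)\le\tfrac16 .
\]

Let $M=\sup_{\xi\ge0}|X|<\infty$. Since $Y$ is bounded, the maximum principle gives
\[
|Y|\le\tfrac18(1+M\xi)e^{-2\xi}.
\]
It follows that
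\[
|Y'(0)+\kappa Y(0)|=\Big|\int_0^\infty e^{-\kappa\xi}(p_2Y+p_3X)\,d\xi\Big|\le0.006+0.126M .
\]
As $X'=(1+\nu^2)\mathbf B'+\nu Y'$, we obtain
\[
-0.05-0.07M\le X'(0)\le0.37+0.07M,\qquad\int_0^\infty|p_1X+p_3Y|\,d\xi\le0.02+0.03M .
\]
Duhamel's formula for $\partial_\xi^2+k^2$ now yields
\[
M\le\Big(1.3^2+\frac{(0.37+0.07M)^2}{0.39^2}\Big)^{1/2}+\frac{0.02+0.03M}{0.39}.
\]
The right side has slope less than $1$ in $M$, and it is less than $2.1$ at $M=2.1$. Hence $M\le2.1$. The same formula then gives $|X'|<1$ everywhere, and
\[
X\ge\tfrac{19}{16}\cos(\xi/2)-0.28\,\xi>0\qquad(0\le\xi\le2).
\]
The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{FGR}]
Let $\beta=b^2/y$, so that $-\beta'=(2g-1)\rho\beta\ge0$. Multiplying $(B,A)$ by a positive constant, we may assume that $\beta y^{1/2}U=1$ at $R_0$. We have
\[
\Gamma=\int_0^\infty\beta\rho^3y^{1/2}\big[(1-2\alpha)U+\alpha(2-\alpha)xW\big]dr .
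\]
On $[0,R]$, Lemma~\ref{core} bounds the bracket below by $[1-2\alpha+\frac38x^2\alpha(2-\alpha)]U$. This expression decreases in $\alpha$. Also
\[
\alpha_+(2-\alpha_+)\ge x\big(1-\tfrac14x+\tfrac49x^2-\tfrac{22}{81}x^3\big)\ge0.92x .
\]
So the bracket is at least $(\tau-\frac1{10}x^3)U$ on $[0,R]$.

\emph{The interval $[0,R_0]$.} Here $\tau-\frac1{10}x^3>0$ and $\beta y^{1/2}U\ge1$. For $\tau\ge\frac14$ we even have $\beta y^{1/2}U\ge\frac54$, since by Lemma~\ref{mode}
\[
\int_{1/10}^{1/4}(2g-1)\frac{d\tau}{2\tau}\ge0.3\log2.5-0.0315>\log\tfrac54 .
\]
The contribution to $\Gamma$ is therefore at least
\[
\Big(\frac12\int_0^{9/10}+\frac18\int_0^{3/4}\Big)\Big(x-\frac{x^4}{10(1-x)}\Big)dx>0.172+0.033>0.2 .
\]

\emph{The interval $[R_0,R]$.} For $r\ge R_0$ we have $g\ge0.788$, so $\rho\beta\le-\frac95\beta'$. The bracket is at least $-\frac1{10}U$, and $y^{1/2}U$ is nonincreasing. Hence the contribution is at least $-0.18\,(1-\beta(R)/\beta(R_0))$.

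\emph{The interval $[R,\infty)$.} Here $(2g-\frac12)\rho>1$, so $y^{1/2}\beta\le e^{-\xi}(y^{1/2}\beta)(R)$. We have
\[
(1-2\alpha)\mathbf B+\alpha(2-\alpha)\mathbf A=\frac{[1-2\alpha+\nu\alpha(2-\alpha)]X+[\alpha(2-\alpha)-\nu(1-2\alpha)]Y}{1+\nu^2}.
\]
Since $0\le\alpha\le\frac{13}{18}$ and $\nu\ge\frac12$, the coefficient of $X$ lies in $[0,\frac45]$, and that of $Y$ has modulus at most $1$. By Lemma~\ref{tail}, the contribution is at least
\[
-(\beta y^{1/2}U)(R)\Big[\tfrac45e^{-2}+\tfrac18\big(\tfrac13+\tfrac{2.1}9\big)\Big]\ge-0.18\,\frac{\beta(R)}{\beta(R_0)} .
\]
Adding the three parts gives $\Gamma>0.2-0.18>0$.
\end{proof}

\section{Proof of the Strichartz estimates}\label{S5}
Let $\cH_\infty$ be the operator in \eqref{evol} with $V$ and $\rho$ replaced by $1$.

\subsection{The flow at infinity}
We use three facts from \cite[Section 3]{AP}, valid for $2<p<\infty$.
\begin{itemize}
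\item For $|t|\le1$, $\|e^{it\Delta}\|_{L^{p'}\to L^p}\lesssim|t|^{2/p-1}$.
\item Convolution with a radial kernel bounded by $(1+r)e^{-r/2}$ maps $L^{p'}$ to $L^p$.
\item The kernel of $F(\sqrt{-\Delta-1/4})$, for $F$ even, is a constant times $\int_r^\infty\hat F'(\xi)(\cosh\xi-\cosh r)^{-1/2}d\xi$.
\end{itemize}

\begin{lemma}\label{free}
For $2<p<\infty$, we have $\|e^{-it\cH_\infty}\|_{L^{p'}\to L^p}\lesssim\min(|t|^{2/p-1},|t|^{-3/2})$. Moreover $e^{-it\cH_\infty}$ maps $L^2$ to $L^q_tL^p_x$ for the exponents of Theorem~\ref{T1}\textup{(4)}.
\end{lemma}
\begin{proof}
Let $D=-\Delta$ and $\Lambda=\sqrt{D(D+2\mu)}$, so that $\cH_\infty^2=\Lambda^2$. The heat semigroup decays exponentially on $L^p$ for $1<p<\infty$. Hence $\Lambda^{-1}=D^{-1/2}(D+2\mu)^{-1/2}$ and
\[
D+\mu-\Lambda=\frac1\pi\int_0^{2\mu}\sqrt{\xi(2\mu-\xi)}\,(D+\xi)^{-1}d\xi
\]
are bounded on $L^p$, and so is $\cH_\infty\Lambda^{-1}$. It therefore suffices to treat $e^{it\Lambda}$. For $|t|\le1$ the bound follows from the one for $e^{it\Delta}$.

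For $|t|\ge1$, write $D=k^2+\frac14$. Then $\Lambda(k)$ is the length of the vector $(k^2+\lambda_0,ck)$, where $c^2=\frac12+2\mu-2\lambda_0\ge0$. So $\Lambda''\ge2(k^2+\lambda_0)/\Lambda\gtrsim1$. The function $\mathfrak m=k/\Lambda'$ is even and smooth, and $\mathfrak m,\mathfrak m',k\mathfrak m'$ have bounded variation. For $F=e^{it\Lambda}$, an integration by parts gives
\[
\hat F'(\xi)=-\frac1t\int(\mathfrak m'+i\xi\mathfrak m)\,e^{it\Lambda+ik\xi}dk .
\]
This is justified by inserting $e^{-\varepsilon\Lambda}$ and letting $\varepsilon\to0$. The term containing $\mathfrak m'$ vanishes at $\xi=0$. Apply van der Corput's lemma to its derivative in $\xi$, and directly to the other term. We get $|\hat F'(\xi)|\lesssim|t|^{-3/2}|\xi|$. The kernel is thus $O(|t|^{-3/2}(1+r)e^{-r/2})$, which proves the decay bound. The Strichartz estimates follow by the $TT^*$ argument.
\end{proof}

The decay bound is integrable in $t$, so $(\cH_\infty-z)^{-1}:L^{5/3}\to L^{5/2}$ is bounded uniformly in $z\notin\R$. Since $w^{1/2}\in L^{10}$, H\"older's inequality gives
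\begin{equation}\label{freeLAP}
\sup_{z\notin\R}\|w^{1/2}(\cH_\infty-z)^{-1}w^{1/2}\|_{L^2\to L^2}<\infty .
\end{equation}

Let $\chi$ be a smooth radial function vanishing near $0$ and equal to $1$ for $r\ge1$. Put $T_1=\chi e^{-in\theta\sigma_3}$ and $T_2=1-\chi$. By \eqref{rho}, the operators
\begin{equation}\label{Qj}
Q_j=T_j\cH-\cH_\infty T_j
\end{equation}
are of first order, and their coefficients and the gradients of these are $O(y)=O(w^4)$.

\subsection{The limiting absorption principle}
\begin{lemma}\label{LAP}
We have $\sup_{z\notin\R}\|w(\cH-z)^{-1}P_cw\|_{L^2\to H^1}<\infty$. The same holds for $\cH_\infty$, with $P_c=1$.
\end{lemma}
\begin{proof}
Let $(\cH-z)u=F$ with $u\in H^2$, and put $\mathcal B=\|w^{-1}F\|\,\|wu\|$. Pair the equation with $Lu=\sigma_3(zu+F)$ and take imaginary parts. Pair it also with $u$ and with $w^2u$. This gives
\[
|\im z|\,\|u\|_{H^1}^2\lesssim|z|\mathcal B,\qquad|z|\|u\|^2\lesssim\|u\|_{H^1}^2+\mathcal B,\qquad|z|\|wu\|^2\lesssim\|wu\|_{H^1}^2+\mathcal B .
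\]
The first two bounds imply $|\im z|\,\|u\|\,\|u\|_{H^1}\lesssim|z|^{1/2}\mathcal B$.

Now let $\mathsf a=\tanh(r/4)$ and $\mathsf d=\mathsf a'+\mathsf a\coth r$. Pair $(L-z\sigma_3)u=\sigma_3F$ with $\mathsf a\,\partial_ru+\frac12\mathsf du$, and take real parts. This multiplier is antisymmetric, so $\operatorname{Re}z$ drops out. The Laplacian contributes
\[
\int\mathsf a'|\partial_ru|^2+\mathsf a\coth r\,s^{-2}|\partial_\theta u|^2-\tfrac14(\Delta\mathsf d)|u|^2 .
\]
Here $\mathsf a'\simeq w^2$. Both $\Delta\mathsf d$ and the radial derivative of the matrix potential are $O(w^2)$. Hence
\[
\|w\nabla u\|^2\lesssim\|wu\|^2+\|w^{-1}F\|\,\|wu\|_{H^1}+|z|^{1/2}\mathcal B .
\]
Together with the third bound above, this gives
\begin{equation}\label{mor}
\|wu\|_{H^1}^2+|z|\|wu\|^2\lesssim\|w^{-1}F\|^2+\|wu\|^2 .
\end{equation}
By \eqref{zas}, $w^{-1}P_cw$ is bounded on $L^2$. So \eqref{mor} proves the lemma for large $|z|$. With \eqref{freeLAP}, it proves the lemma for $\cH_\infty$ and all $z$.

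Suppose the lemma fails for $\cH$. Then there are $z_j\to\lambda$ and $u_j=(\cH-z_j)^{-1}P_cF_j$ with $\|w^{-1}F_j\|\to0$ and $\|wu_j\|=1$. By \eqref{calc}, $\lambda$ is real and $|\lambda|\ge\lambda_0$. By \eqref{mor}, $wu_j$ is bounded in $H^1$. Applying \eqref{freeLAP} to $T_1u_j$ and using \eqref{Qj}, we see that $w^{1/2}u_j$ is bounded in $L^2$. So a subsequence of $wu_j$ converges in $L^2$ to a nonzero limit.

On the other hand, let $v$ be a test function in a single mode. By \eqref{green}, $w(\cH-\bar z_j)^{-1}\sigma_3v$ is bounded in $L^2$. Hence $\ip{u_j}v\to0$, and the limit vanishes. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}(4)]
By duality and interpolation, $w(\cH-z)^{-1}P_cw$ is uniformly bounded from $H^{-1/2}$ to $H^{1/2}$. The same bound then holds for the spectral density of $\cH P_c$, conjugated by $w$ in the same way. Let $P_\pm$ be the spectral projections onto $\pm[\lambda_0,\infty)$. By \eqref{norm}, Stone's formula and Plancherel's theorem,
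\[
\Big\|\int e^{it\cH}P_\pm F\,dt\Big\|^2\simeq\Big|\iint\ip{\sigma_3e^{-i(t-t')\cH}P_\pm F(t')}{F(t)}\,dt\,dt'\Big|\lesssim\|w^{-1}F\|^2_{L^2_tH^{-1/2}} .
\]
The dual inequality is the asserted smoothing estimate. Both inequalities hold for $\cH_\infty$ as well.

Let $u(t)=e^{-it\cH}P_cu(0)$. Then $(i\partial_t-\cH_\infty)T_ju=Q_ju$, and
\[
\|w^{-1}Q_ju\|_{L^2_tH^{-1/2}}\lesssim\|wu\|_{L^2_tH^{1/2}}\lesssim\|u(0)\| .
\]
We recall the Christ-Kiselev lemma \cite{CK}: an integral operator that is bounded from $L^{q_1}_t$ to $L^{q_2}_t$, with values in Banach spaces and $q_1<q_2$, stays bounded when its kernel is restricted to $t'<t$. Since $q>2$, this lemma and Lemma~\ref{free} bound $T_1u$ and $T_2u$ in $L^q_tL^p_x$.
\end{proof}

We will also need the inhomogeneous estimates. On a time interval $[0,T]$, let
\[
S=L^3_{t,x}\cap L^4_{t,x}\cap w^{-1}L^2_{t,x},\qquad S^*=L^{3/2}_{t,x}+L^{4/3}_{t,x}+wL^2_{t,x}.
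\]
Let $S_1$ and $S_1^*$ be the corresponding spaces with one spatial derivative. If $i\partial_t\eta=\cH\eta+P_cF$ and $\eta=P_c\eta$, then
\begin{equation}\label{inh}
\|\eta\|_{S_1}\lesssim\|\eta(0)\|_{H^1}+\|F\|_{S_1^*},\qquad\Big\|\int_0^Te^{it\cH}P_cF\,dt\Big\|_{H^1}\lesssim\|F\|_{S_1^*},
\end{equation}
uniformly in $T$.

Without derivatives, these follow from Theorem~\ref{T1}(4), its dual, and the Christ-Kiselev lemma. The one exception is the retarded bound $wL^2_{t,x}\to w^{-1}L^2_{t,x}$, which follows from Lemma~\ref{LAP} and Plancherel's theorem. The operator $\cH$ commutes with the flow, and $\cH+\sigma_3\Delta$ is multiplication by a bounded matrix. So the estimates hold with two derivatives. Complex interpolation, for each pair of component spaces, gives \eqref{inh}. Here we use that $W^{1,p}=(1-\Delta)^{-1/2}L^p$; see \cite[Section 2]{AP}.

\section{Proof of the asymptotic stability}\label{S6}
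We prove Theorem~\ref{T2} for $t\to+\infty$. The other direction follows by time reversal.

\textbf{Step 1: Global existence.} The functions $V$ and $\nabla V$ are bounded. So the usual contraction argument with the Strichartz estimates of \cite{AP} gives local well-posedness for $h\in H^1$. The solution has locally finite $S_1$ norm, preserves equivariance, and conserves
\[
\mathcal E(\Psi)=\int|\nabla\Psi|^2+\tfrac\mu2(1-|\Psi|^2)^2 .
\]
For small $h$,
\[
\mathcal E(V+h)-\mathcal E(V)=\tfrac12\ip{Lu}u+O(\|h\|_{H^1}^3)\simeq\|h\|_{H^1}^2 .
\]
Thus the solution is global and $\|h(t)\|_{H^1}\lesssim\epsilon$.

\textbf{Step 2: The radiation.} In setting (F), regard $\zeta$ as a function on $\HH^2$ and write
\[
u=\zz\zeta+\bar\zz\,\sigma_1\bar\zeta+\eta,\qquad\zz=\ip{\sigma_3u}\zeta,\qquad\eta=P_cu .
\]
In setting (E), put $\zz=0$ and $\eta=u$. Then $|\zz|+\|\eta\|_{H^1}\lesssim\epsilon$. On $[0,T]$ let
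\[
\mathcal X=\|\eta\|_{S_1},\qquad\mathcal Z=\|\zz\|_{L^4_t}^2 .
\]

Split $\mathcal N=\mathcal N_2+\mathcal N'$, where $\mathcal N_2$ collects the terms that are quadratic in $(\zz,\bar\zz)$ and do not contain $\eta$. By \eqref{zas}, $|\zeta|+|\nabla\zeta|\lesssim w^2$. We place the terms of degree $0$ or $1$ in $\eta$ in $wL^2_{t,x}$, those of degree $2$ in $L^{3/2}_{t,x}$, and those of degree $3$ in $L^{4/3}_{t,x}$. H\"older's inequality gives
\begin{equation}\label{N}
\|\mathcal N_2\|_{S_1^*}\lesssim\mathcal Z,\qquad\|\mathcal N'\|_{S_1^*}\lesssim\mathcal Y:=\epsilon\mathcal Z+\epsilon\mathcal X+\mathcal X^2+\mathcal X^3 .
\end{equation}
By \eqref{inh},
\begin{equation}\label{X}
\mathcal X\lesssim\epsilon+\mathcal Z+\mathcal Y .
\end{equation}

\textbf{Step 3: The internal mode.} Assume (F). We have $i\dot\zz-\omega\zz=\ip{\mathcal N}\zeta$. In each term containing $\eta$, estimate one factor in $w^{-1}L^2$ and the others by the $H^1$ bound. This gives
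\begin{equation}\label{zeq}
\|i\dot\zz-\omega\zz\|_{L^2_t}\lesssim\mathcal Z+\epsilon\mathcal X .
\end{equation}

The contribution of the internal mode to $h$ is $\zz b-\bar\zz ae^{2i\theta}$. Hence the coefficients of $\zz^2$, $|\zz|^2$ and $\bar\zz^2$ in $\mathcal N_2$ lie in the modes $2$, $0$ and $-2$. The first of them is
\[
\Sigma=2\rho\,(b^2-2ab,\ 2ab-a^2)^T .
\]
Let $\Xi(\lambda)=\int_0^Te^{it\lambda}\zz(t)^2dt$. Project Duhamel's formula for $\eta$ onto mode $2$. By \eqref{calc}, \eqref{inh} and \eqref{N},
\[
\|\Xi(\cH_2)\sigma_3\Sigma\|\lesssim\epsilon+\mathcal Y .
\]

By Proposition~\ref{FGR} and continuity, $|\ip\Sigma{\Theta_2(\cdot,\lambda)}|\gtrsim1$ on a compact interval $I\subset(\lambda_0,\infty)$ centered at $2\omega$. Since $\Sigma$ decays like $y^{8/5}$, formula \eqref{dft} with $F=\mathbf 1_I|\Xi|^2$ extends by approximation to $v=\sigma_3\Sigma$ and $\tilde v=\Sigma$. With \eqref{calc}, we get
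\[
\int_I|\Xi|^2d\lambda\lesssim\ip{(\mathbf 1_I|\Xi|^2)(\cH_2)\sigma_3\Sigma}\Sigma\lesssim\|\Xi(\cH_2)\sigma_3\Sigma\|^2\lesssim(\epsilon+\mathcal Y)^2 .
\]
Outside $I$ we use the identity
\[
i(\lambda-2\omega)\,\Xi(\lambda)=\big[e^{it\lambda}\zz^2\big]_0^T+2i\int_0^Te^{it\lambda}\zz\,(i\dot\zz-\omega\zz)\,dt .
\]
With \eqref{zeq}, it gives $\|\Xi\|_{L^2(\R\setminus I)}\lesssim\epsilon^2+\epsilon(\mathcal Z+\epsilon\mathcal X)$. Since $\|\Xi\|_{L^2(\R)}=\sqrt{2\pi}\,\mathcal Z$, we conclude that
\begin{equation}\label{Zb}
\mathcal Z\lesssim\epsilon+\mathcal Y .
\end{equation}
In setting (E) this bound is trivial.

\textbf{Step 4: Conclusion.} For small $\epsilon$, \eqref{X} and \eqref{Zb} give
\[
\mathcal X+\mathcal Z\lesssim\epsilon+\mathcal X^2+\mathcal X^3
\]
uniformly in $T$. By continuity in $T$, $\mathcal X+\mathcal Z\lesssim\epsilon$ on $[0,\infty)$. Thus $\mathcal N\in S_1^*$, and by \eqref{inh} the function $e^{it\cH}\eta(t)$ converges in $H^1$ to some $u_+=P_cu_+$. Since $\zz\in L^4_t$ and $\dot\zz$ is bounded, $\zz(t)\to0$. This proves the scattering statement.

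Finally, $h\in L^4_{t,x}$. Also $h$ is uniformly continuous in time with values in $L^4$, because it is bounded in $H^1$ and $\partial_th$ is bounded in $H^{-1}$. So $\|h(t)\|_{L^4}\to0$. Interpolation with the $H^1$ bound gives the same for all $2<p<\infty$. \qed

\appendix
\section{The vortex profile}\label{app}
The function $T=\tanh^n(r/2)$ satisfies $\Delta_nT=0$. Hence $T$ is a subsolution of \eqref{ode}, and $1$ is a supersolution. Solve between them on $[1/j,j]$ and let $j\to\infty$. This gives a solution with $T\le\rho\le1$. The bounded function $\rho e^{in\theta}$ solves the stationary equation away from one point, so it is smooth. Thus $\rho\sim cr^n$ at the origin, with $c>0$. At an interior point where $\rho=1$ we would have $\rho''>0$, so $\rho<1$.

Since $(sT^2(\rho/T)')'=-\mu sT\rho(1-\rho^2)<0$, the quotient $\rho/T$ decreases. Therefore $\rho'\le n\rho/s$.

Next, $(s\rho')'=s\rho\,\Pi$, where $\Pi=n^2/s^2-\mu(1-\rho^2)$. At a first zero of $\rho'$ we would have $\Pi\le0$. The function $\Pi$ is strictly decreasing as long as $\rho'\le0$. So $\rho'$ would remain negative, contradicting $\rho(\infty)=1$. This proves \eqref{rho}.

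If $\tilde\rho$ is another nonnegative solution of \eqref{ode}, then $U=\tilde\rho/\rho$ is smooth at the origin and satisfies
\[
(s\rho^2U')'=\mu s\rho^4U(U^2-1).
\]
So $U$ increases if $U(0)>1$, and decreases if $U(0)<1$. Since $U(\infty)=1$, we must have $U(0)=1$, and hence $U\equiv1$.

\end{document}
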